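\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Fin}{\mathcal{F}}
\newcommand{\Neg}{\mathcal{N}}
\newcommand{\Eu}{\mathcal{E}}
\newcommand{\sm}{\wedge}

\title{The nilpotence theorem in homotopy type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a constructive proof, in homotopy type theory, of the nilpotence theorem of Devinatz,
Hopkins and Smith, in the following form: every stable map from a finite complex with only
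odd-dimensional cells to $S^0$ is smash-nilpotent. We also prove that every element of positive
degree in the stable homotopy groups of spheres is nilpotent. The first half of the paper constructs
a cyclic power operation, and the second half deduces the theorem from it. The argument appears to
be new for ordinary spaces as well. It uses no complex cobordism, no Steenrod algebra and no
spectral sequence.
\end{abstract}

\section{Introduction}

The subject of this paper is the following theorem of homotopy type theory.

\begin{theorem}\label{main}
Let $Y$ be a finite spectrum all of whose cells have odd dimension, and let $f:Y\to\Sph$ be a map to
the sphere spectrum. Then there is an $m$ such that $f^{\sm m}:Y^{\sm m}\to\Sph$ is zero.
\end{theorem}

For ordinary spaces this is equivalent to the nilpotence theorem of Devinatz, Hopkins and Smith
\cite{dhs}, on which chromatic homotopy theory rests. We recover the usual formulations in section
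\ref{sec:nil}, and Nishida's theorem \cite{nishida} in section \ref{sec:spheres}. We work in the
type theory of \cite{hottbook}, without excluded middle, choice or Whitehead's principle.

Since Brunerie's work on the James construction and $\pi_4(S^3)$ \cite{james,phd}, it has been shown
in type theory that the homotopy groups of spheres are finitely presented (Barton and Campion, see
\cite{blmm}), the $2$-primary stable stems have been computed through degree $13$ \cite{kryazhev},
and the spheres admitting an H-space structure have been determined (Yang, see \cite{hart}). The
proof in \cite{dhs} needs much more: the Thom spectra of the spaces $\Omega SU(n)$, Adams spectral
sequences based on them, and the stable splitting of $\Omega^2S^{2n+1}$. We take a different route.

Here is the idea. Suppose that we quotient the category of finite spectra by a thick subcategory,
and that in the quotient
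\begin{enumerate}
\item[(1)] some map $Y\to\Sph$, where $Y$ has cells of positive dimension only, has a section, and
\item[(2)] some power of a prime $p$ is zero.
\end{enumerate}
We show that the quotient is then trivial. The tool is the $p$-th smash power $P$ together with its
cyclic symmetry (sections \ref{sec:power} and \ref{sec:three}). Starting from $x_0=1$, we form
twisted cohomotopy classes $x_{j+1}=P(x_j)\,a^c$ on products of lens spaces, where $a$ is an Euler
class. As $P$ multiplies connectivity by $p$, hypothesis (1) forces the powers of $x_j$ to tend to
zero, in a suitable sense, when $j$ is large (section \ref{sec:up}). Hypothesis (2) implies that if
the powers of $x_{j+1}$ tend to zero, then so do those of $x_j$. This is the most delicate step, and
it occupies section \ref{sec:down}. Hence $1=0$ in the quotient. Finally, a Young symmetrizer
produces a quotient satisfying (1) and (2) out of the map $f$ of theorem \ref{main} (section
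\ref{sec:nil}).

Several ingredients have a history. Nishida \cite{nishida} obtained nilpotence by combining extended
powers with the Kahn--Priddy theorem. The use of the diagonal in section \ref{sec:up} iterates a
known proof of the latter, see Jones \cite{jones} and Balderrama \cite{balderrama}. Lowering the
$p$-adic valuation of an integer with a power operation is the mechanism of \cite{mnn} and
\cite{csy}. Our theorem \ref{trivial} is, classically, a case of the conjecture of May which is
deduced in \cite{mnn} from the nilpotence theorem, and the induction on $j$ is modeled on the drop
of chromatic height under the Tate construction \cite{kuhn}. The symmetrizers are those of Jeff
Smith \cite[appendix C]{ravenel}, and our use of them resembles that of Kuhn and Lloyd \cite{kl}
and, rationally, that of Kimura \cite{kimura}. In type theory, a symmetric form of the square was
used in \cite{lw} to study the Steenrod squares.

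The proofs below have not been checked in a proof assistant.

\section{Remarks on the stable category}

This section fixes the language: stable families of types, finite spectra, and induction on the
cells of a base. Only ordinary categories occur. Existence always means mere existence. Our goals
are propositions and each proof makes finitely many choices, so we can freely choose
representatives, cones and skeleta.

\subsection{Stable families}

Given a type $A$ and two families of pointed types $X$, $X'$ over $A$, we write
$[X,X']_A$ for the set-truncation of $(a:A)\to(X_a\to_\bullet X'_a)$. The
\emph{Spanier--Whitehead category} $\St(A)$ has as objects the formal desuspensions $\Sigma^{-n}X$,
and
\[\{\Sigma^{-n}X,\Sigma^{-n'}X'\}_A:=\operatorname{colim}_k\,[\Sigma^{k-n}X,\Sigma^{k-n'}X']_A.\]
We pass to its Rezk completion \cite[section 9.9]{hottbook}, so that objects can be defined by
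universal properties.

This category is triangulated by the fiberwise cofiber sequences. The usual proof
\cite[chapter 1]{margolis} applies: it needs the Puppe sequence, the map of cofibers induced by a
commuting square, and the pasting of pushouts, and we apply these constructions for each $a:A$. In
the same way, the smash product \cite{ljungstrom} makes $\St(A)$ symmetric monoidal, and it is exact
in each variable. We write $\Sph$ for the unit, $S^n$ for $\Sigma^n\Sph$, and $E^m$, $x^m$ for smash
powers, except that powers of an endomorphism of an object are composition powers. The category
$\St(A)$ is obtained from the homotopy category of pointed families by inverting $S^1$, so a
symmetric monoidal functor defined on the latter and sending $S^1$ to an invertible object extends
to $\St(A)$, and so do monoidal isomorphisms between such functors (cf.\ \cite[section 4]{voevodsky}).

A map $g:A\to A'$ gives an exact symmetric monoidal functor $g^*$. It has an exact left adjoint
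$g_!$, the wedge over the fibers of $g$. The functor $g_!$ commutes with base change, and
$g_!(E\sm g^*E')\cong g_!E\sm E'$ because the smash product commutes with wedges. We leave pullbacks
along projections implicit. In particular an object $K$ of $\St:=\St(\mathbf 1)$ is also an object of
$\St(A)$. We write $|E|$ for the pushforward of $E$ to $\St$, and $\bar x:|E|\to K$ for the adjoint
of $x:E\to K$. We say that $x$ \emph{factors through} a map $y$ if $x=y\circ z$ for some $z$.

\begin{lemma}\label{square}
Let $E_1\xrightarrow{\alpha}E_2\xrightarrow{\beta}E_3$ be part of a triangle, and let $y$, $y'$ be
maps to $\Sph$. If $y\sm\alpha=0$ and $y'\sm\beta=0$, then $y\sm y'\sm E_2=0$. In particular, if
$\eta$ is invertible and $Q$ is the cone of $y:\eta\to\Sph$, then $y^2\sm Q=0$.
\end{lemma}

\begin{proof}
The map $y'\sm E_2$ factors through $\alpha$, so $y\sm y'\sm E_2$ factors through $y\sm\alpha$. For
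the second claim, we use $\Sph\to Q\to\Sigma\eta$. The first map is killed by $y$. So is the second,
because the symmetry of $\eta\sm\eta$ is a scalar, so that $y\sm\eta$ is a scalar multiple of
$\eta\sm y$.
\end{proof}

\subsection{Finite spectra}

A \emph{finite spectrum} with cells of dimensions $n_1,\dots,n_k:\Z$ is an iterated extension of
$S^{n_1},\dots,S^{n_k}$ in $\St$. Finite spectra form a subcategory $\Fin$. We write $\Fin_{\le n}$
and $\Fin_{\ge n}$ for those which can be built with cells of dimension at most $n$, respectively at
least $n$. The cells of a smash product are the products of the cells of the factors.

Since $\{S^i,S^j\}=0$ for $i<j$, every map from $\Fin_{\le n}$ to $\Fin_{\ge n+1}$ is zero, and the
cells of $K$ can be sorted by dimension. This gives triangles $K_{\le n}\to K\to K_{\ge n+1}$ and
subquotients $K_{[m,n]}$. We will often use the following consequences.
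\begin{itemize}
\item A map from an object of $\Fin_{\le n}$ lifts along any map whose cone is in $\Fin_{\ge n+1}$.
\item A map from $K$ to an object $L$ of $\Fin_{\ge n}$ extends to $K_{\ge n}$. The extension is
  unique if $L$ is in $\Fin_{\ge n+1}$.
\end{itemize}
In particular, for $s\ge1$, a map $K\to\Sph$ induces a map $K_{[-s,r]}\to\Sph$.

A subcategory $\Neg$ of $\Fin$ is \emph{thick} if it contains $0$ and is closed under shifts, cones
and retracts. It is then closed under smash product with finite spectra, and the Verdier quotient
$\Fin/\Neg$ is triangulated and symmetric monoidal. A map of $\Fin$ is \emph{negligible} if it
becomes zero in $\Fin/\Neg$, or equivalently if it factors through an object of $\Neg$. Maps are maps
of $\Fin$ unless we say that they are in the quotient.

\subsection{Finite bases}

A \emph{finite complex} is a type obtained from the empty type by finitely many pushouts along maps
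$S^{n-1}\to\mathbf 1$. Each pushout adds a cell of dimension $n$, whose \emph{center} is the new
point. A product of finite complexes is a finite complex.

\begin{lemma}\label{cells}
Let $A$ be a finite complex with cells of dimensions $n_1,\dots,n_k$, let $A'$ be a type, and let
$\iota_i:A'\to A'\times A$ be given by the $i$-th center. Every object $E$ of $\St(A'\times A)$ is an
iterated extension of the objects $\iota_{i!}\Sigma^{n_i}\iota_i^*E$.
\end{lemma}

\begin{proof}
By the projection formula we may assume that $A'=\mathbf 1$ and $E=\Sph$. Let $A_i$ be the $i$-th
stage of $A$ and $a_i$ its new center. The fibers of the maps $A_i\to A$, with a base point added,
filter $\Sph$. By the flattening lemma, the $i$-th quotient is $a\mapsto S^{n_i}\sm(a_i=a)_+$.
\end{proof}

Using the adjunctions $\iota_{i!}\dashv\iota_i^*$, we get the following.

\begin{corollary}\label{cellcor}
Let $A$ be a finite complex of dimension $D$ with $k$ cells, and let $E$, $E'$ be in $\St(A)$.
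\begin{enumerate}
\item[(a)] If the fibers of $E$ are all in $\Fin_{\ge n}$, or all in a thick subcategory $\Neg$, then
  so is $|E|$.
\item[(b)] If the fibers of $E$ are in $\Fin_{\le r}$ and those of $E'$ are in $\Fin_{\ge r+D+1}$,
  then $\{E,E'\}_A=0$.
\item[(c)] A map $E\to E'$ which is an isomorphism on each fiber is an isomorphism.
\item[(d)] In $\St(A'\times A)$, a composite of $k$ maps, each of which vanishes on every
  $A'\times\{a\}$, is zero.
\end{enumerate}
\end{corollary}

A \emph{line of rank $d$} is an invertible object of $\St(A)$ whose fibers are isomorphic to $S^d$.

\begin{lemma}\label{lines}
A family $\xi$ of pointed $d$-spheres over a finite complex $A$ is a line.
\end{lemma}

\begin{proof}
Let $U_n$ be the type of pointed types merely equivalent to $S^n$. The map
$\xi_a\sm-:U_n\to U_{n+d}$ is merely equal to $\Sigma^d$, so by the Freudenthal suspension theorem
its connectivity tends to infinity with $n$. For large $n$, its fibers over $S^{n+d}$ therefore have
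a section over $A$, constructed cell by cell. This is a family $\xi'$ with
$\xi\sm\xi'\simeq S^{n+d}$.
\end{proof}

Let $q:\tilde A\to A$ be a map whose fibers are finite sets. The fiber of $q^*q_!E'$ at $x$ is a
finite wedge in which $E'_x$ is a summand, so there is a projection $q^*q_!E'\to E'$.

\begin{lemma}\label{covering}
If $A$ is a finite complex, the induced map $\{E,q_!E'\}_A\to\{q^*E,E'\}_{\tilde A}$ is a bijection.
\end{lemma}

\begin{proof}
When $E$ is pushed forward from a point, this says that finite sums in $\St$ are products. The
general case follows from lemma \ref{cells} and the five lemma.
\end{proof}

The \emph{transfer} $\Delta:\Sph\to q_!\Sph$ is the map corresponding to the identity of $\Sph$. It
commutes with base change.

\section{Definition of the cyclic power}\label{sec:power}

We fix a prime $p$. For $z:K(\Z,2)$, the type $(z=0)$ is a circle. Let $\lambda_z$ be its suspension,
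pointed by the north pole. The south pole gives the \emph{Euler class} $a:\Sph\to\lambda$.

Let $B=K(\Z/p,1)$ be the fiber of multiplication by $p$ on $K(\Z,2)$, with base point $b_0$ and
projection $t:B\to K(\Z,2)$. We pull $\lambda$ and $a$ back along $t$. For $l\ge1$, let $C_l$ be the
family over $B$ of $l$-fold joins of the circles $(t(b)=0)$. Its fibers are spheres $S^{2l-1}$, and we
have a triangle
\begin{equation}\label{eq:sphere}
(C_l)_+\longrightarrow\Sph\xrightarrow{\ a^l\ }\lambda^l.
\end{equation}
The total space $B_l$ of $C_l$ is the lens space of \cite{lens}. It is a connected finite complex
with one cell in each dimension from $0$ to $2l-1$. Indeed, $B_1$ is a circle, and $B_{l+1}$ is the
pushout of $B_l$ and $B_1$ along a bundle of $(2l-1)$-spheres over $B_1$. Over $B_l$, the family
$\lambda$ is a line, and we also write $a$ for the corresponding map $\lambda^{-1}\to\Sph$.

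Let $G$ be the family of $p$-element sets $G_b:=(b=b_0)$. Its total space over $B_l$ is the covering
$q:S^{2l-1}\to B_l$, so that $G_+=q_!\Sph$. Note that $q^*a=0$. We write
$\nabla:G_+\to\Sph$ for the fold map, we put $\tau:=\nabla\circ\Delta$, and we define $F$ by the
triangle
\[\Sph\xrightarrow{\ \Delta\ }G_+\xrightarrow{\ \pi\ }F.\]

We would like to define the smash product of $G$ copies of a pointed type $X$. A direct definition
involves coherence data growing with $p$. Instead we cut it out, stably, from the cartesian power
$X^G:=(G\to X)$.

\begin{proposition}\label{power}
For every finite complex $A$ and every $l\ge1$, there is a symmetric monoidal functor
\[P:\St(A)\to\St(A\times B_l)\]
which commutes with pullback in $A$, and such that $q^*P(E)\cong E^p$ as symmetric monoidal functors
of $E$. For pointed families $X$ there are maps $\delta_X:X\to P(X)$, which are compatible with smash
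products and natural for maps of pointed families.
\end{proposition}

The functor $P$ is not additive, and $\delta$ is not natural for stable maps.

\begin{proof}
Let $X$ be a pointed family over $A$ and let $j:A\to A\times B$ be given by $b_0$. Then $j^*X^G$ is
the cartesian product of $p$ copies of $X$. The cofiber sequence
$X\vee X'\to X\times X'\to X\sm X'$ is stably split by the projections, so by induction the
projections $\rho_I:j^*X^G\to X^{\sm I}$ give a natural isomorphism
\[j^*X^G\cong\bigoplus_{\emptyset\ne I\subseteq\Z/p}X^{\sm I}\quad\text{in }\St(A).\]
We write $\rho$ for $\rho_{\Z/p}$. As $p$ is prime, $\Z/p$ acts freely on its nonempty proper
(decidable) subsets. We choose a set $\mathcal I$ of representatives of the orbits, and we let
\[i:R(X):=j_!\Big(\bigoplus_{I\in\mathcal I}X^{\sm I}\Big)\longrightarrow X^G\]
be adjoint to the inclusion. Let $\varepsilon:X^G\to P(X)$ be the map to a cone of $i$, and let
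$\delta_X$ be the inclusion of the constant functions followed by $\varepsilon$. So far everything
makes sense over $A\times B$, for any type $A$.

The components of $j^*i$ are the translates of the inclusions. A translation followed by $\rho_J$ is
a projection followed by a permutation of the factors. Hence $j^*i$ is an isomorphism onto the sum of
the $X^{\sm J}$ with $J$ proper, and $j^*\varepsilon$ is identified with $\rho$.

We now restrict to $A\times B_l$. By lemma \ref{covering}, the $\rho_I$ with $I\in\mathcal I$ define a
map $X^G\to R(X)$. Its composite with $i$ is an isomorphism on fibers, hence an isomorphism. So $i$ is
a split monomorphism and $\varepsilon$ is its cokernel. As $i$ is natural in $X$, this makes $P$ a
functor on the homotopy category of pointed families, and $\delta$ is natural.

Consider the pointwise product $\mu:X^G\sm X'^G\to(X\sm X')^G$. We have
$\rho\circ j^*\mu=\rho\sm\rho$ up to the order of the factors. This can be checked on
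$j^*X^G\times j^*X'^G$, because a product maps onto a smash product by a stably split epimorphism.
By adjunction and the projection formula, $\varepsilon\mu$ vanishes on $R(X)\sm X'^G$ and on
$X^G\sm R(X')$. It therefore induces a unique map $P(X)\sm P(X')\to P(X\sm X')$. This map and
$\delta_\Sph:\Sph\to P(\Sph)$ are isomorphisms on fibers, hence isomorphisms. The associativity,
symmetry and unit laws hold for $\mu$, pointwise in $G$, and they pass to $P$ because smash products
of the maps $\varepsilon$ are split epimorphisms. The same goes for the compatibility of $\delta$ and
of $\rho$ with products.

Finally $P(S^1)$ is pulled back from the connected type $B_l$ and its fibers are isomorphic to $S^p$,
so some suspension of it is a family of spheres. It is invertible by lemma \ref{lines}, and $P$
extends to $\St(A)$.
\end{proof}

\section{Three computations over lens spaces}\label{sec:three}

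We need to know the effect of $P$ on integers, the map $\delta$ on spheres, and one consequence of
duality for lens spaces.

\paragraph{Integers}

\begin{proposition}\label{integers}
For $n\ge1$ we have $P(n)=n+n'\tau$ in $\{\Sph,\Sph\}_{B_l}$, where $n'=(n^p-n)/p$.
\end{proposition}

\begin{proof}
Let $[n]$ be the set with $n$ elements, so that $[n]_+=\Sph^{\oplus n}$, and write $n$ as the
diagonal $\Delta_n:\Sph\to[n]_+$ followed by the sum $\nabla_n$. The map
$([n]^G)_+\to([n]_+)^G\to P([n]_+)$ is an isomorphism on fibers. The family $[n]^G$ consists of the
$n$ constant functions and of $n'$ copies of $G$. Hence
\[P([n]_+)\cong\Sph^{\oplus n}\oplus G_+^{\oplus n'},\]
and the first $n$ inclusions are the images under $P$ of the inclusions $\Sph\to[n]_+$. By
adjunction and by lemma \ref{covering}, maps out of $G_+$ and maps into $G_+$ can be computed after
applying $q^*$, where $P$ is the $p$-th smash power. We find that $P$ sends the $i$-th projection
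$[n]_+\to\Sph$ to the projection onto the $i$-th copy of $\Sph$, that $P(\nabla_n)$ has components $1$
and $\nabla$, and that $P(\Delta_n)$ has components $1$ and $\Delta$.
\end{proof}

\paragraph{The diagonal}

\begin{proposition}\label{diagonal}
Over $B_l$ there is an isomorphism $S^2\sm\lambda^{p-1}\cong P(S^2)$ which carries $S^2\sm a^{p-1}$ to
$\delta_{S^2}$.
\end{proposition}

\begin{proof}
We use cohomology with coefficients in $\Fp$, with the Thom isomorphism and the Gysin sequence
\cite{phd,lm}. A stable map $\varphi$ between oriented families of spheres has a class $e(\varphi)$ in
the cohomology of the base, defined by $\varphi^*U'=e(\varphi)U$ where $U$, $U'$ are the Thom classes.
It is natural, and multiplicative for composition and smash product. Let $z:=e(a)$ in
$H^2(K(\Z,2))$, and write $t$ for its pullback to $B$. The Gysin sequences of the two circle bundles
show that the even part of $H^*(K(\Z,2)\times B)$ is $\Fp[z,t]$.

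Consider $\delta_\lambda:\lambda\to P(\lambda)$ over $K(\Z,2)\times B$, as in the first paragraph of the
proof of proposition \ref{power}. A suspension of $P(\lambda)$ is a family of spheres. It is
orientable, since permuting the factors of $(S^2)^{\sm p}$ has degree $1$, and we orient it like
$\lambda^p$ over $b_0$. Then $D(z,t):=e(\delta_\lambda)$ is a homogeneous polynomial of degree $p-1$.
Over $K(\Z,2)\times\{b_0\}$ we have $\delta_\lambda\circ a=a^p$, so $D(z,0)=z^{p-1}$.

For $0<i<p$, we pull back along $b\mapsto(i\cdot t(b),b)$. Each $g:G_b$ gives a point of the circle
$(i\cdot t(b)=0)$, hence a meridian of its suspension. So the constant function at the south pole is
equal to the base point of $\lambda^G$, and $\delta_\lambda\circ a$ becomes zero. This gives
$D(it,t)\cdot it=0$. Therefore
\[D(z,t)=\prod_{0<i<p}(z-it)=z^{p-1}-t^{p-1},\]
and restricting to $\{0\}\times B$ we get $e(\delta_{S^2})=-t^{p-1}$.

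We have $\{S^2\sm(C_{p-1})_+,P(S^2)\}_B=\{S^2,P(S^2)\}_{B_{p-1}}$, which is zero by corollary
\ref{cellcor}(b). By \eqref{eq:sphere}, we can write $\delta_{S^2}=\psi\circ(S^2\sm a^{p-1})$. Then
$e(\psi)=-1$, which means that the degree of $\psi$ on the fibers is $-1$ modulo $p$. Over $B_l$,
consider
\[S^2\sm\lambda^{p-1}\xrightarrow{\ \Delta\sm1\ }G_+\sm S^2\sm\lambda^{p-1}\longrightarrow P(S^2),\]
where the second map is adjoint to an isomorphism between the pullbacks along $q$. This composite has
degree $\pm p$, and it vanishes on $S^2\sm a^{p-1}$ because $q^*a=0$. Adding a multiple of it to
$\psi$, we obtain a map of degree $-1$, hence an isomorphism.
\end{proof}

\begin{corollary}\label{kp}
For every map $f:Y\to\Sph$ in $\St$ there is a $c\ge1$ such that, over every $B_l$, the map
$f\sm a^c:Y\sm\lambda^{-c}\to\Sph$ factors through $P(f)$.
\end{corollary}

\begin{proof}
For some $n\ge1$, the map $\Sigma^{2n}f$ comes from a map of pointed types $f':Y'\to S^{2n}$. We have
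$P(f')\circ\delta_{Y'}=\delta_{S^{2n}}\circ f'$. By proposition \ref{diagonal}, $\delta_{S^{2n}}$ is
identified with $S^{2n}\sm a^c$ for $c=n(p-1)$. We smash this equation with the inverse of
$P(S^{2n})\cong S^{2n}\sm\lambda^c$.
\end{proof}

\paragraph{The fundamental class}

Over $B_l$ we have $|G_+|=S^{2l-1}_+$. Let $\iota:\Sph\to|G_+|$ be the inclusion of a point, and let
$u:=|\pi|\circ\iota:\Sph\to|F|$. The next result replaces Atiyah duality for lens spaces. Its proof is
a finite version of the proof of the Adams isomorphism.

\begin{proposition}\label{fundamental}
Let $k\ge1$ and $l=2k$. Then $u$ factors through $|F\sm a^k|:|F\sm\lambda^{-k}|\to|F|$.
\end{proposition}

\begin{proof}
Let $\nu_n:\Sph\to Q_n$ be the map to the cone of $a^k:\lambda^{-k}\to\Sph$ over $B_n$, and write
$\nu$, $Q$ when $n=l$. We have to show that $|F\sm\nu|\circ u=0$. It is enough to show that
$|G_+\sm\nu|\circ\iota$ factors through $|\Delta\sm Q|$.

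Let $\Gamma_n:=B_l\times_BB_n$, with projections $\alpha$ to $B_l$ and $\beta$ to $B_n$, and put
$\Phi_n(E):=\beta_!\alpha^*E$ for $E$ in $\St(B_l)$. The map $\Gamma_n\to B_l\times B_n$ is a $p$-fold
covering. Smashing its transfer with $E$ and pushing forward to $B_n$ gives a natural map
$T:|E|\to\Phi_n(E)$ between exact functors. It is compatible with restriction from $B_{n+1}$ to $B_n$,
and at the base point it is $|\Delta\sm E|:|E|\to|G_+\sm E|$.

We claim that for $E=Q$ and every $i$, the map of towers indexed by $n$
\[T:\{S^i,|E|\}\longrightarrow\{S^i,\Phi_n(E)\}_{B_n}\]
has pro-zero kernel and cokernel. (A tower is \emph{pro-zero} if each term receives the zero map from
some later term.) By the five lemma for towers and lemma \ref{cells}, it is enough to treat the case
where $E$ is the pushforward of $\Sph$ from a point. Then $T$ is $\Delta:\Sph\to G_+$, and lemma
\ref{covering} identifies the map above with the map $\{S^i,\Sph\}\to\{S^i\sm S^{2n-1}_+,\Sph\}$ induced
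by $S^{2n-1}\to\mathbf 1$. It is injective, and its cokernel is pro-zero because
$S^{2n-1}\to S^{2n+1}$ is homotopic to a constant. This proves the claim. So there is an $n$ such that,
for every $\theta:\Sph\to\Phi_n(Q)$, the fiber $\theta_0$ of $\theta$ at the base point factors through
$|\Delta\sm Q|$.

It remains to find $\theta$ with $\theta_0=|G_+\sm\nu|\circ\iota$. The two pullbacks of $a$ to
$\Gamma_n$ are isomorphic, and $\Phi_n(\Sph)=(C_l)_+$. By the projection formula, $\Phi_n(\nu)$ is
therefore identified with
\[1\sm\nu_n:(C_l)_+\to(C_l)_+\sm Q_n.\]
We have $a^l\sm Q_n=0$ by lemma \ref{square}. By \eqref{eq:sphere}, $\nu_n$ lifts to a map
$\theta:\Sph\to(C_l)_+\sm Q_n$. The fiber $Q_0$ of $Q_n$ is $\Sph\oplus S^{1-2k}$, so
$\{\Sph,\Sigma^{2l-1}Q_0\}=0$, and the fiber of $\nu_n$ has only one lift to $S^{2l-1}_+\sm Q_0$. Both
$\theta_0$ and $|G_+\sm\nu|\circ\iota$ are such lifts, so they are equal.
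\end{proof}

\section{Connectivity of the iterated Euler classes}\label{sec:up}

In this section and the next one, we fix a thick subcategory $\Neg$ of $\Fin$.

\begin{definition}
Let $s\ge1$. A map $y:Z\to\Sph$ of $\Fin$ is \emph{$(s,r)$-small} if for every $K$ in $\Fin_{\le r}$
and every map $K\to Z$, the composite $K\to\Sph$ factors through a negligible map $K'\to\Sph$ with $K'$
in $\Fin_{\ge-s}$.
\end{definition}

A map which factors through a small map is small. Moreover, $y$ is $(s,r)$-small if and only if the
induced map $Z_{[-s,r]}\to\Sph$ is negligible. In one direction we take $K'=Z_{[-s,r]}$. In the other we
take $K=Z_{\le r}$, we extend $K\to K'$ to $Z_{[-s,r]}$, and we use the uniqueness of the induced map.

The next lemma says that taking powers improves $r$ at a bounded cost in $s$.

\begin{lemma}\label{powers}
Let $s\ge1$, let $Z$ be in $\Fin_{\ge-s}$, and let $z:Z\to\Sph$ be negligible on $Z_{\le0}$. Then $z^m$
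is $(s+1,m-1)$-small for every $m\ge1$.
\end{lemma}

\begin{proof}
Let $q_i:Z\to Z_i:=Z_{\ge i}$ be the quotient map, for $i=0,1$. We have $z=z_0q_0$ in $\Fin$ and
$z=z_1q_1$ in $\Fin/\Neg$, for some $z_0$ and $z_1$. Put $W:=(Z^m)_{\ge-s-1}$. The quotient maps out of
$Z^m$ extend uniquely to maps
\[\varphi_i:W\to Z_1^i\sm Z_0^{m-i},\qquad\psi_i:W\to Z_1^i\sm Z\sm Z_0^{m-i-1}.\]
By uniqueness, $\varphi_i=(1\sm q_0\sm1)\psi_i$ and $\varphi_{i+1}=(1\sm q_1\sm1)\psi_i$. So in the
quotient,
\[(z_1^i\sm z_0^{m-i})\varphi_i=(z_1^i\sm z\sm z_0^{m-i-1})\psi_i
=(z_1^{i+1}\sm z_0^{m-i-1})\varphi_{i+1}.\]
The map $W\to\Sph$ induced by $z^m$ is $z_0^m\varphi_0$, which is therefore equal to $z_1^m\varphi_m$ in
the quotient. As $Z_1^m$ is in $\Fin_{\ge m}$, the map $\varphi_m$ vanishes on $W_{\le m-1}$.
\end{proof}

A \emph{class of rank $d$} consists of a finite complex $A$, a line $\eta$ of rank $d$ over $A$ and a
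map $x:\eta\to\Sph$. We say that it is $(s,r)$-small if $\bar x:|\eta|\to\Sph$ is. Given two classes
over $A$, the map $\overline{x\sm x'}$ factors through $\bar x\sm\bar x'$, by means of the map
$|\eta\sm\eta'|\to|\eta|\sm|\eta'|$ adjoint to the product of the units.

A class of negative rank is nilpotent for dimensional reasons. What matters is to have bounds which
do not depend on the base, and this is the purpose of the following definition.

\begin{definition}
Let $\Eu$ be a family of classes of the same rank, whose bases may vary, and let $n$ be an integer. We
say that $\Eu$ is \emph{$n$-null} if there is an $s\ge1$ such that, for every $r\ge0$, there is an
$m\ge1$ such that $n\cdot x^m$ is $(s,r)$-small for all $x$ in $\Eu$.
\end{definition}

Given $c\ge1$, we let $\Eu^+$ be the family of the classes
\[x^+:=P(x)\sm a^c:P(\eta)\sm\lambda^{-c}\to\Sph\qquad\text{over }A\times B_l,\]
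for all $x$ in $\Eu$ and all $l\ge1$. They all have rank $pd-2c$. We let $\Eu_0$ consist of the
identity of $\Sph$ over the point, and we put $\Eu_{j+1}:=\Eu_j^+$.

\begin{proposition}\label{up}
Let $f:Y\to\Sph$ have a section in $\Fin/\Neg$, where the cells of $Y$ have dimensions between $1$ and
$N$, and let $c$ be given by corollary \ref{kp}. If $p^j>N$, then $\Eu_j$ is $1$-null.
\end{proposition}

\begin{proof}
We first show, by induction on $j$, that for $x$ in $\Eu_j$ the map $f\sm\bar x$ factors through a map
$g:L\to\Sph$ with $L$ in $\Fin_{\ge p^j}$. For $j=0$ we take $g=f$. Suppose that it holds for $x$. By
adjunction, $f\sm x$ factors through $g$ over $A$. By corollary \ref{kp}, the map
$f\sm x^+=f\sm P(x)\sm a^c$ factors through $P(f\sm x)$, hence through $P(g)$. Now $P(g)$ is pulled back
from $B_l$, so $f\sm\overline{x^+}$ factors through the pushforward $|P(L)|$ from $B_l$. The fibers of
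$P(L)$ are isomorphic to $L^p$, so $|P(L)|$ is in $\Fin_{\ge p^{j+1}}$.

Now let $p^j>N$, let $x:\eta\to\Sph$ be in $\Eu_j$, and let $z:Z\to\Sph$ be induced by $\bar x$, where
$Z:=|\eta|_{\ge-N-1}$. The fiber of $Y\sm|\eta|\to Y\sm Z$ is in $\Fin_{\le-2}$, so maps from
$Y\sm|\eta|$ to $L$ or to $\Sph$ extend uniquely to $Y\sm Z$. Hence $f\sm z$ factors through $g$, and it
vanishes on $Y\sm Z_{\le0}$, which is in $\Fin_{\le N}$. Since $f$ has a section in the quotient, $z$ is
negligible on $Z_{\le0}$. By lemma \ref{powers}, $x^{r+1}$ is $(N+2,r)$-small for every $r$.
\end{proof}

\section{From $\Eu^+$ back to $\Eu$}\label{sec:down}

We start by comparing $P(x)$ with the ordinary powers of $x$.

\begin{lemma}\label{divides}
For every class $x$ over $A$, the pullback of $x^{4pl}$ to $A\times B_l$ factors through $P(x)$.
\end{lemma}

\begin{proof}
Let $Q$ be the cone of $P(x)$. On each $A\times\{b\}$ it is the cone of $x^p$, so $x^{2p}\sm Q$ vanishes
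there by lemma \ref{square}. As $B_l$ has $2l$ cells, corollary \ref{cellcor}(d) gives
$x^{4pl}\sm Q=0$. In particular, $x^{4pl}$ followed by $\Sph\to Q$ is zero.
\end{proof}

\begin{proposition}\label{down}
Suppose that $\Eu^+$ is $1$-null and that $\Eu$ is $n$-null, with $n\ge1$. Then $\Eu$ is $n'$-null, where
$n'=(n^p-n)/p$.
\end{proposition}

The first hypothesis will show that a power of $x$ is a transfer, and the second one that $n'$ times
another power of $x$ kills this transfer.

\begin{proof}
Let $d$ be the rank of $\Eu$, and let $s_0$ and $s_1$ be the values of $s$ in the two hypotheses. We put
$s_2:=s_0+ps_1+1$. Given $r\ge s_2$, we choose, in this order,
\begin{itemize}
\item $m_0$ such that the $m_0$-th powers of the classes of $\Eu^+$ are $(s_0,r+ps_1)$-small,
\item $k:=cm_0$ and $l:=2k$,
\item $r_1\ge r$ such that $pm_0d+r_1-(p-1)s_1\ge r+2l$,
\item $m_1$ such that $n\cdot x^{m_1}$ is $(s_1,r_1)$-small for all $x$ in $\Eu$,
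\item $m:=4pl(m_0+m_1)$.
\end{itemize}
We will show that $n'\cdot x^{m_1+m}$ is $(s_1+s_2,r-s_2)$-small for all $x$ in $\Eu$, which proves the
proposition.

Let $x:\eta\to\Sph$ be in $\Eu$, with base $A$. We introduce the objects
\[Z:=|\eta^{m_1}|_{\ge-s_1},\qquad W:=Z_{\le r_1},\qquad K:=|\eta^m|_{\le r},\]
with the maps $z$, $w$ and $y$ to $\Sph$ induced by $x^{m_1}$, $x^{m_1}$ and $x^m$. By the choice of
$m_1$, the map $nw$ is negligible. Let $H$ be the pushforward of $P(\eta^{m_0})$ along
$A\times B_l\to B_l$, and let $h:H\to\Sph$ be adjoint to $P(x^{m_0})$. By the projection formula, the
adjoint of $(x^+)^{m_0}$ is
\[\chi:=\overline{h\sm a^k}:M\to\Sph,\qquad\text{where }M:=|H\sm\lambda^{-k}|.\]
By the choice of $m_0$, the map $\chi$ is $(s_0,r+ps_1)$-small.

\paragraph{First step}
We construct a map $\varphi:K\to H\sm P(W)$ over $B_l$ such that $(h\sm P(w))\circ\varphi=y$.

Over $A$, the map $x^{m_1}$ factors through $z$. So over $A\times B_l$, lemma \ref{divides} shows that
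$x^m$ factors through $P(x^{m_0})\sm P(z)$. Pushing forward to $B_l$ and restricting to $K$, we see that
$y$ factors through $h\sm P(z)$. The fibers of $H$ are isomorphic to $|\eta^{pm_0}|$, which is in
$\Fin_{\ge pm_0d}$, and the cone of $W^p\to Z^p$ is in $\Fin_{\ge r_1+1-(p-1)s_1}$. By the choice of
$r_1$, the cone of $H\sm P(W)\to H\sm P(Z)$ has its fibers in $\Fin_{\ge r+2l}$. Corollary
\ref{cellcor}(b) now provides the lift $\varphi$.

We put $\theta:=(h\sm1)\circ\varphi:K\to P(W)$, and we consider the triangle
\begin{equation}\label{eq:triangle}
|P(W)|\xrightarrow{\ |\Delta\sm1|\ }|G_+\sm P(W)|\xrightarrow{\ \varpi\ }C:=|F\sm P(W)|,
\end{equation}
where $\varpi=|\pi\sm1|$. Its three objects are in $\Fin_{\ge-ps_1}$. We define
\begin{align*}
v&:K\xrightarrow{\ \iota\sm K\ }|G_+|\sm K=|G_+\sm K|\xrightarrow{\ |1\sm\theta|\ }|G_+\sm P(W)|,\\
\omega&:=\overline{\nabla\sm P(w)}:|G_+\sm P(W)|\to\Sph.
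\end{align*}
Since $P(w)\circ\theta=y$ and $\bar\nabla\circ\iota=1$, we have $\omega\circ v=y$.

\paragraph{Second step}
We show that $\varpi\circ v$ factors through a negligible map whose source is in $\Fin_{\ge-s_2+1}$.

We have $\varpi v=|F\sm\theta|\circ(u\sm K)$. Proposition \ref{fundamental} gives a map $\sigma$ with
$u=|F\sm a^k|\circ\sigma$. Hence $\varpi v$ is the composite
\[K\xrightarrow{\sigma\sm K}|F\sm\lambda^{-k}\sm K|\xrightarrow{|1\sm\varphi|}
|F\sm\lambda^{-k}\sm H\sm P(W)|\longrightarrow M\sm C\xrightarrow{\chi\sm C}C,\]
where the third map comes from the unit $H\sm\lambda^{-k}\to M$ and the projection formula. The map
$\chi$ factors through $M_{\ge-s_0}$. Put $M':=M_{[-s_0,r+ps_1]}$. The cone of
$M'\sm C\to M_{\ge-s_0}\sm C$ is in $\Fin_{\ge r+1}$ and $K$ is in $\Fin_{\le r}$, so we obtain
\[\varpi\circ v=(\chi'\sm C)\circ v'\qquad\text{for some }v':K\to M'\sm C,\]
where $\chi':M'\to\Sph$ is induced by $\chi$. The map $\chi'$ is negligible, and $M'\sm C$ is in
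$\Fin_{\ge-s_2+1}$.

The targets of $y$, $v$, $v'$ and $\varpi$ are all in $\Fin_{\ge-s_2+1}$. So $y$, $v$ and $v'$ extend
uniquely to $\hat K:=K_{\ge-s_2}$, and the equations between them persist. Writing $\hat y$ and $\hat v$
for the extensions, we have $\hat y=\omega\hat v$, and $\varpi\hat v$ is negligible.

\paragraph{Third step}
We show that $n'\cdot w\sm\hat y$ is negligible.

The map $nw$ factors through an object $L$ of $\Neg$. Then $\overline{P(nw)}$ factors through $|P(L)|$,
which is in $\Neg$ by corollary \ref{cellcor}(a). By proposition \ref{integers}, we have in the quotient
\[n\cdot\overline{P(w)}+n'\cdot\overline{\tau P(w)}=0.\]
We smash this equation with $w$. The first term disappears because $nw$ is negligible, and
$\overline{\tau P(w)}=\omega\circ|\Delta\sm1|$. So, in the quotient, $n'\cdot w\sm\omega$ vanishes on
$W\sm|P(W)|$. By the triangle \eqref{eq:triangle} smashed with $W$, there is a map
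$\zeta:W\sm C\to\Sph$ of the quotient such that $n'\cdot w\sm\omega=\zeta\circ(W\sm\varpi)$. Therefore
\[n'\cdot w\sm\hat y=\zeta\circ(W\sm\varpi\hat v)=0\quad\text{in }\Fin/\Neg.\]

\paragraph{Conclusion}
The adjoint of $x^{m_1+m}$ factors through the induced map $Z\sm|\eta^m|_{\ge-s_2}\to\Sph$, whose
restriction to $W\sm\hat K$ is $w\sm\hat y$. As $r_1\ge r$ and $s_1\le s_2$, the cone of
$W\sm\hat K\to Z\sm|\eta^m|_{\ge-s_2}$ is in $\Fin_{\ge r+1-s_2}$, so maps from $\Fin_{\le r-s_2}$ lift to
$W\sm\hat K$. This object is in $\Fin_{\ge-s_1-s_2}$. By the third step, $n'\cdot x^{m_1+m}$ is
$(s_1+s_2,r-s_2)$-small.
\end{proof}

Putting propositions \ref{up} and \ref{down} together gives the result announced in the introduction.

\begin{theorem}\label{trivial}
Let $\Neg$ be a thick subcategory of $\Fin$. Suppose that $p^e:\Sph\to\Sph$ is negligible for some $e$,
and that some map $Y\to\Sph$ with $Y$ in $\Fin_{\ge1}$ has a section in $\Fin/\Neg$. Then $\Sph$ is in
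$\Neg$.
\end{theorem}

\begin{proof}
Every family $\Eu$ is $p^e$-null, because $p^e\bar x$ factors through $p^e:\Sph\to\Sph$. Integers prime
to $p$ are invertible in the quotient, so multiplying by them does not affect smallness. If $n=p^i$ with
$i\ge1$, then $n'$ is $p^{i-1}$ times an integer prime to $p$. Applying proposition \ref{down} $e$ times,
we find that $\Eu$ is $1$-null as soon as $\Eu^+$ is.

By proposition \ref{up}, some $\Eu_j$ is $1$-null, hence so is $\Eu_0$. This says that the identity of
$\Sph$ is negligible, so $\Sph$ is a retract of an object of $\Neg$.
\end{proof}

\section{The nilpotence theorem}\label{sec:nil}

Given a map $f:Y\to\Sph$ of $\Fin$ and a prime $p$, let $\Neg_p(f)$ consist of the finite spectra $K$
such that $d\cdot f^m\sm K=0$ for some $m\ge0$ and some $d$ prime to $p$. It is thick by lemma
\ref{square}. By the same lemma it contains the cone of every integer prime to $p$, so these integers
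are invertible in the quotient.

\begin{lemma}\label{bezout}
If $\Sph$ is in $\Neg_p(f)$ for every $p$, then $f^m=0$ for some $m$.
\end{lemma}

\begin{proof}
One prime gives $d\cdot f^m=0$ with $d\ne0$. Increasing $m$, we also have $d_p\cdot f^m=0$ with $d_p$
prime to $p$, for each of the primes $p$ dividing $d$. These integers have no common factor.
\end{proof}

We say that a finite spectrum is \emph{even}, or \emph{odd}, if the dimensions of all its cells are.
Lifts to skeleta and extensions to quotients are unique for maps between even spectra, because there
are no cells in adjacent dimensions. So an even spectrum $K$ has functorial cellular homology groups
$H_n(K):=\{S^n,K_{[n,n]}\}$, which are free on the cells. The product of cells gives a symmetric
monoidal isomorphism $H_*(K)\otimes H_*(L)\cong H_*(K\sm L)$, without signs. An endomorphism of $K$ which
is zero on homology sends each $K_{\le n}$ into $K_{\le n-2}$, so it is nilpotent under composition.

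\begin{lemma}[J.~Smith]\label{smith}
Given $p$ and $r\ge0$, there are an $m$, an element $\gamma$ of the integral group ring of the symmetric
group on $m$ letters, and an integer $h$ prime to $p$, such that $\gamma^2=h\gamma$, and such that
$\gamma$ is zero on $(\Z^r)^{\otimes m}$ but not on $(\Z^{r+1})^{\otimes m}$.
\end{lemma}

\begin{proof}
Take the Young symmetrizer of the diagram whose rows have lengths $(p-1)i$ for $1\le i\le r+1$. A Young
symmetrizer satisfies $\gamma^2=h\gamma$, where $h$ is the product of the hook lengths, and it is nonzero
on $(\Z^n)^{\otimes m}$ exactly when the diagram has at most $n$ rows \cite[lectures 4 and 6]{fh}. In the
row of length $(p-1)i$, the box in column $(p-1)j-k$, where $1\le j\le i$ and $0\le k\le p-2$, has hook
length $p(i-j)+k+1$. This is prime to $p$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
We fix $p$ and we check the two hypotheses of theorem \ref{trivial} for $\Neg:=\Neg_p(f)$. Lemma
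\ref{bezout} then concludes.

\paragraph{A negligible endomorphism}
Let $r$ be the number of cells of $Y$, and consider the triangle
\[Y\xrightarrow{\ f\ }\Sph\longrightarrow V\longrightarrow\Sigma Y.\]
The spectra $V$ and $\Sigma Y$ are even, with $r+1$ and $r$ cells. Let $m$, $\gamma$, $h$ be as in lemma
\ref{smith}. The element $\gamma$ acts on $K:=V^m$ and on $(\Sigma Y)^m$, compatibly. It is zero on the
homology of $(\Sigma Y)^m$, so $\gamma^s=0$ on $(\Sigma Y)^m$ for some $s\ge1$.

The map $f\sm V:Y\sm V\to V$ vanishes on $Y\sm\Sph$, so it extends to $Y\sm\Sigma Y$. Taking $m$-th smash
powers, we see that $f^m\sm K$ extends to $Y^m\sm(\Sigma Y)^m$. Hence $f^m\sm\gamma^s=0$ as a map
$Y^m\sm K\to K$, and
\[h^s\cdot f^m\sm K=f^m\sm(h^s-\gamma^s).\]
Let $X$ be the cone of $h-\gamma:K\to K$. As $h^s-\gamma^s$ is divisible by $h-\gamma$ on both sides, the
smash products of $h^sf^m$ with $K\to X$ and with $X\to\Sigma K$ are zero. By lemma \ref{square}, $X$ is
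in $\Neg$. Finally $\gamma(h-\gamma)=0$, so $\gamma:K\to K$ extends to $X$ and is negligible.

\paragraph{A map with a section}
Let $d$ be the least degree such that $\gamma$ is nonzero on $H_d(K)$. On this group, $\gamma/h$ is a
nonzero idempotent matrix over $\Z_{(p)}$, so no power of $\gamma$ is zero modulo $p$. Some power
$\gamma^i$ vanishes on $K_{\le d-2}$, hence extends to a map $g:K_{\ge d}\to K$. The composite
\[K_{\ge d}\xrightarrow{\ g\ }K\xrightarrow{\ \gamma\ }K\longrightarrow K_{\ge d}\]
is negligible, and it acts on $H_d$ as $\gamma^{i+1}$. Restricting it to a suitable bottom cell, we get a
map $v:S^d\to K_{[d,d]}$ which is negligible in $K_{\ge d}$, and which has degree prime to $p$ on one of
the summands $S^d$ of $K_{[d,d]}$. In the quotient, $v$ lifts to $\Sigma^{-1}K_{\ge d+2}$. Therefore the
composite
\[\Sigma^{-1}K_{\ge d+2}\longrightarrow K_{[d,d]}\longrightarrow S^d\]
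has a section in the quotient. Its $d$-fold desuspension is a map $f':Y'\to\Sph$ which has a section in
the quotient, where $Y'$ is odd and in $\Fin_{\ge1}$.

\paragraph{A negligible power of $p$}
Let $n$ exceed the number of cells of $Y'$, and let $\kappa$ be the sum of all the permutations of the
factors of $Y'^n$. Permutations act on $S^n$ by their sign, so $\Sigma^n\kappa$ is the antisymmetrizer on
the even spectrum $(\Sigma Y')^n$. It is zero on homology, hence $\kappa^j=0$ for some $j$. But
$f'^n\circ\kappa=n!\cdot f'^n$, so $(n!)^j\cdot f'^n=0$. As $f'^n$ has a section in the quotient, the
integer $(n!)^j$ is negligible, and so is its $p$-primary part.
\end{proof}

We now derive the more familiar statements. Let $\upsilon:\Sph\to V$ be a map of finite spectra whose
cone is even. A map $g$ of $\St(A)$ is \emph{$V$-null} if $\upsilon\sm g=0$.

\begin{corollary}\label{forms}
There is an $m$, depending only on $\upsilon$, such that for every type $A$, any smash product of $m$
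$V$-null maps of $\St(A)$ is zero, and so is any composite of $m$ $V$-null maps.
\end{corollary}

\begin{proof}
The fiber $f:Y\to\Sph$ of $\upsilon$ has odd source, so $f^m=0$ for some $m$. A $V$-null map with target
$E$ factors through $f\sm E$. By induction, a smash product or a composite of $m$ such maps, with target
$E'$, factors through $f^m\sm E'$.
\end{proof}

For ordinary spaces, the skeleta of the complex cobordism spectrum $MU$ are examples of such a $V$. If a
map $g:K\to E$ with finite source is zero in $MU\sm E$, then it is $V$-null for one of these skeleta. So
the argument of corollary \ref{forms} shows that $g$ is smash-nilpotent, and in particular that the
kernel of the Hurewicz map $\pi_*R\to MU_*R$ of a ring spectrum consists of nilpotent elements. This is
the theorem of \cite{dhs}. Conversely, that theorem implies theorem \ref{main} for spaces, because
$\pi_*MU$ is concentrated in even degrees.

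\section{Application to the stable stems}\label{sec:spheres}

We write $\pi_n^s:=\{S^n,\Sph\}$. By the Freudenthal suspension theorem this is $\pi_{2n+2}(S^{n+2})$.
In this section only, we use the theorem of Barton and Campion that the homotopy groups of spheres are
finitely presented abelian groups \cite{blmm}. We first need to know that the stable ones are torsion,
and we get this from a form of the Kahn--Priddy theorem.

\begin{proposition}\label{torsion}
Let $n\ge1$ and let $p$ be a prime. Every $\alpha:\pi_n^s$ factors through the transfer
$\bar\tau:(B_l)_+\to\Sph$ for some $l$. Moreover, the group $\pi_n^s$ is finite.
\end{proposition}

\begin{proof}
Let $c$ be given by corollary \ref{kp} for $\alpha$, and let $l=2c$. By proposition \ref{fundamental},
$u\circ\alpha$ factors through $|F\sm\alpha\sm a^c|$, hence through the object $|F\sm P(S^n)|$. This
object is in $\Fin_{\ge pn}$, so $u\circ\alpha=0$. Therefore $\iota\circ\alpha=|\Delta|\circ y$ for some
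$y:S^n\to(B_l)_+$, and composing with $\bar\nabla$ gives $\alpha=\bar\tau\circ y$.

We have $q^*\tau=p$, so $\tau\circ\nabla=p\nabla$ and $\tau^2=p\tau$. Thus $(\tau-p)^2=-p(\tau-p)$. On the
other hand, $\tau-p$ vanishes on the fibers, so it is nilpotent by corollary \ref{cellcor}(d). Hence
$\tau-p$ is killed by a power of $p$, and $\alpha$ is the sum of a multiple of $p$ and of a torsion
element. A finitely presented abelian group is the sum of a finite group and of a free one, and here the
free part is divisible by $p$, so it is zero.
\end{proof}

\begin{corollary}[Nishida's theorem]
For every $n\ge1$ and every $\alpha:\pi_n^s$, there is an $m$ such that $\alpha^m=0$ in $\pi_{mn}^s$.
\end{corollary}

\begin{proof}
For every $p$, the cone of $\alpha$ is in $\Neg_p(\alpha)$ by lemma \ref{square}, so
$\alpha:S^n\to\Sph$ is an isomorphism in the quotient. As $\alpha$ has finite order, a nonzero integer is
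negligible, hence so is a power of $p$. Theorem \ref{trivial} and lemma \ref{bezout} apply.
\end{proof}

Equality in $\pi_{mn}^s$ is decidable, so there is a least such $m$. The corollary therefore defines, in
type theory, the function which sends an element of a positive stable stem to its order of nilpotence.

\end{document}
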